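\documentclass[11pt,reqno]{amsart}
\usepackage[hmargin=3.3cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Int}{int}

\title[Periodic orbits of geodesible vector fields]{Periodic orbits of geodesible vector fields\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A vector field is geodesible if its orbits are geodesics of some Riemannian metric. On 3-manifolds, the volume-preserving ones are the Reeb vector fields of stable Hamiltonian structures. We prove the Seifert conjecture for all smooth geodesible vector fields, without assuming an invariant volume: a closed oriented 3-manifold carries one with no periodic orbit if and only if it is a torus bundle over the circle. We also describe the structure of the aperiodic examples.
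\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we carry the three-dimensional Weinstein conjecture beyond volume-preserving dynamics. It was proved for contact forms by Taubes \cite{Ta}, and for stable Hamiltonian structures (SHS) on manifolds other than torus bundles by Hutchings and Taubes \cite{HT}. Cardona and Rechtman \cite{CR} then analyzed the SHS without periodic orbits. All these flows preserve a volume and a transverse plane field. We show that the plane field alone forces a periodic orbit, and we determine exactly which manifolds are exceptions.

\subsection{Background notions}
Throughout, $M$ is a closed connected oriented 3-manifold and $I=[0,1]$. Objects are $C^\infty$ unless another regularity is specified. A non-singular vector field $X$ on $M$ is \emph{geodesible} if its orbits are geodesics of some Riemannian metric. Equivalently \cite{Gl,Su}, after a reparametrization of $X$ there is a 1-form $\alpha$ with
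\begin{equation}\label{eq:geod}
\alpha(X)=1,\qquad \iota_Xd\alpha=0 .
\end{equation}
This says that the flow preserves the transverse plane field $\ker\alpha$. If it also preserves a volume form $\mu$, then $(\alpha,\iota_X\mu)$ is a SHS with Reeb vector field $X$, and every SHS arises in this way. In general there is no invariant volume: for instance, the suspension of any surface diffeomorphism is geodesible. We call $X$ \emph{aperiodic} if it has no periodic orbit.

\subsection{Results on periodic orbits}
Seifert asked whether every non-singular vector field on $S^3$ has a periodic orbit, and K.~Kuperberg \cite{Ku} found a smooth counterexample. For geodesible vector fields on a manifold that is not a torus bundle, a periodic orbit was known to exist in two cases. One is the volume-preserving case \cite{HT}, obtained independently by Rechtman \cite{Re} when $M=S^3$ or $\pi_2(M)\neq0$. The other is the real analytic case \cite{Re}. The general smooth case remained open, see the discussion in \cite{Ca}. Our main result settles it.

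\begin{thm}\label{thm:main}
A closed connected oriented 3-manifold admits an aperiodic geodesible vector field if and only if it is a torus bundle over $\mS^1$.
\end{thm}

\begin{Corollary}
Assume that $M$ is not a torus bundle over $\mS^1$, for example $M=S^3$. Then:
\begin{itemize}
\item[-] for any Riemannian metric, every oriented foliation of $M$ by geodesics has a closed leaf;
\item[-] for any Riemannian metric, every non-singular vector field on $M$ that is parallel to its curl has a periodic orbit, whether or not it is divergence-free;
\item[-] if $M$ is an invariant submanifold of the Reeb flow of a contact form or of a SHS, on a manifold of any dimension, then $M$ contains a closed Reeb orbit.
\end{itemize}
\end{Corollary}

In the first two cases $\alpha$ is the metric dual of the vector field, taken of unit length in the first. In the third it is the restriction of the contact or stabilizing form.

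\subsection{Results on aperiodic vector fields}
One direction of Theorem~\ref{thm:main} is an explicit construction. The other comes from the following description, which extends that of \cite[Theorem 3]{CR} to dissipative flows. An \emph{annular continuum} in a surface is a decreasing intersection of closed annuli, each essential in the interior of the previous one.

\begin{thm}\label{thm:structure}
Let $X$ be an aperiodic vector field on $M$ satisfying \eqref{eq:geod}. Then $M$ is a torus bundle over $\mS^1$, and one of the following holds:
\begin{enumerate}
\item $d\alpha=0$, and $X$ is orbit equivalent to the suspension of a diffeomorphism of $T^2$.
\item There are disjoint compact invariant sets $E_1,\dots,E_k$, with $k\geq1$. Each is the suspension of an annular continuum and has arbitrarily small neighborhoods diffeomorphic to $T^2\times I$. On each component of $M\setminus\bigcup E_i$, the form $\alpha\wedge d\alpha$ does not change sign, and $X$ is orbit equivalent to the suspension of a diffeomorphism of the open annulus isotopic to the identity.
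\end{enumerate}
\end{thm}

The examples that we build on arbitrary torus bundles are dissipative. For SHS, the existence of aperiodic examples on hyperbolic torus bundles was left open in \cite{CR}. A short addition to the results of that paper excludes them.

\begin{thm}\label{thm:SHS}
An aperiodic Reeb vector field of a SHS on $M$ has a global section diffeomorphic to $T^2$, and $M$ is $T^3$ or a positive parabolic torus bundle.
\end{thm}

When a volume $\mu$ is preserved, the function $\alpha\wedge d\alpha/\mu$ is a first integral. The arguments of \cite{HT,Re,CV,CR} begin by cutting $M$ along its regular levels. Here there is no first integral. We only have the invariant set $Z=\{d\alpha=0\}$, which need not be stratified and may contain attractors.

Two ingredients replace the cutting. The first is an approximation lemma that moves the flux of $d\alpha$ away from $Z$. It gives a section of the flow near $Z$, and it allows us to reverse the sign of $d\alpha$ on one side of $Z$. The second is an existence result for holomorphic curves when the contact condition degenerates along $Z$. These curves give sections on the rest of $M$, and surface dynamics finishes the proof. We use an existence theorem for holomorphic curves due to Hutchings, but not the main theorem of \cite{HT}.

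Several ideas come from earlier work. Projections of holomorphic curves through every point are used as transverse surfaces in \cite{CDR}, and such surfaces are combined with Schwartzman's criterion \cite{Sc} in \cite{CDHR}. Our choice of a level of small energy follows the pattern of the almost existence theorems \cite{HZ,FH}. Lemma~\ref{lem:gamma} is a version of the perturbation of confoliations \cite{ET}. The treatment of invariant continua goes back to Cartwright and Littlewood \cite{CL}, and is close to \cite{Ko,KLN}.

\subsection{Structure of the paper}
The tools are collected in \textsection\ref{sec:prelim}. In \textsection\ref{sec:Z} we modify $\alpha$ near $Z$, and in \textsection\ref{sec:curves} we construct the holomorphic curves. Theorem~\ref{thm:structure} is proved in \textsection\ref{sec:aper}. In \textsection\ref{sec:bundles} we complete the proof of Theorem~\ref{thm:main} and prove Theorem~\ref{thm:SHS}.

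\section{Preliminaries}\label{sec:prelim}

\subsection{Geodesible vector fields and local sections}
Fix $X$ and $\alpha$ satisfying \eqref{eq:geod}, and any positive volume form $\mu$. Define the function $f$ and the set $Z$ by
$$d\alpha=f\,\iota_X\mu,\qquad Z=f^{-1}(0).$$
Then $\alpha\wedge d\alpha=f\mu$. The flow $\varphi_t$ of $X$ preserves $\alpha$, so it preserves $Z$ and the sign of $f$.

\begin{defi}
A compact invariant set $K$ has a \emph{local section} if there is a closed 1-form $\eta$ on a neighborhood of $K$ with $\eta(X)>0$.
\end{defi}

As in \cite{Ti}, we can shrink the neighborhood, perturb $\eta$ and multiply it by a constant so that $\eta=dp$ for a map $p$ to $\R/\Z$. The surface $F=p^{-1}(0)$ is transverse to $X$, and we orient it by $\iota_X\mu$. The set $K\cap F$ is compact and meets every orbit in $K$. The return map $h$ is a diffeomorphism between neighborhoods of $K\cap F$ in $F$, and it preserves the orientation and $d\alpha|_F$. We also call $(F,h)$ a local section.

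\begin{lemma}[Schwartzman \cite{Sc}]\label{lem:Sch}
Let $\eta_0$ be a closed 1-form near a compact invariant set $K$. If $\int\eta_0(X)\,d\nu>0$ for every ergodic invariant probability measure $\nu$ on $K$, then $K$ has a local section.
\end{lemma}

\begin{proof}
By ergodic decomposition and weak compactness of probability measures, the averages of $\eta_0(X)$ over orbit segments in $K$ of a large length $T$ are all positive. Take $\eta=\int_0^T\varphi_t^*\eta_0\,dt$.
\end{proof}

\subsection{Holomorphic curves}
A \emph{$J$-curve} in an almost complex manifold is a proper $J$-holomorphic map from a Riemann surface without boundary, non-constant on each component.

\begin{theorem}[Hutchings \cite{H1}]\label{thm:Hut}
Let $\alpha_0$ be a contact form on $M$ and $\Omega=d(e^r\alpha_0)$ on $\R\times M$. There is $L>0$ with the following property. For every $\Omega$-compatible almost complex structure $J$ and every $q\in(-2,2)\times M$, there is a connected $J$-curve $u$ in $(-2,2)\times M$ through $q$ with $\int u^*\Omega\leq L$.
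\end{theorem}

This is the finiteness of the first elementary spectral invariant $c_1$ of \cite{H1}, see also \cite{H2}. It rests on the isomorphism between embedded contact homology and Seiberg--Witten Floer cohomology. To obtain the form above, view $(\R\times M,\Omega)$ as the symplectization of a non-degenerate contact form $\alpha_1$, so that $[-2,2]\times M$ lies strictly between the levels $-R$ and $0$ in the new coordinates. Change $J$ outside $[-2,2]\times M$ so that it is cylindrical beyond these two levels. By the definition of $c_1$, there is a curve through $q$ whose positive ends have total action at most $L=c_1(M,\alpha_1)+1$. By Stokes' theorem, $L$ bounds its area below the level $0$.

\begin{theorem}[Rivi\`ere--Tian \cite{RT}]\label{thm:RT}
Let $J$ be a smooth almost complex structure that is compatible with a symplectic form near each point. An integral 2-cycle whose oriented tangent planes are almost everywhere complex lines is the current of integration over a $J$-curve.
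\end{theorem}

It gives a compactness statement that only needs $C^0$-convergence.

\begin{lemma}\label{lem:compact}
Let $J$ be as in Theorem~\ref{thm:RT}, on a manifold $A$ with a Hermitian metric. Let $J_n\to J$ uniformly, and let $u_n$ be $J_n$-curves of uniformly bounded area. Then a subsequence converges as currents to a $J$-curve $u$ of finite area, possibly empty. Every limit in $A$ of points on the curves of this subsequence lies on $u$.
\end{lemma}

\begin{proof}
By the Federer--Fleming theorem, a subsequence converges to an integral cycle $T$. Let $\varpi$ be the fundamental 2-form of the metric. On $J_n$-complex lines, $\varpi$ is $1+o(1)$ times the area form. Hence, for a compactly supported function $\chi\geq0$,
$$\int\chi\,d\|T\|\leq\lim_n\int_{u_n}\chi\,d\mathrm{Area}=T(\chi\varpi)\leq\int\chi\,d\|T\|.$$
By the equality case of Wirtinger's inequality, Theorem~\ref{thm:RT} applies to $T$. Moreover, the area measures of the $u_n$ converge to $\|T\|$.

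The last claim now follows from the monotonicity lemma, whose constants are uniform here. Indeed, in a small chart a constant symplectic form uniformly tames all the $J_n$ with $n$ large. Let $a(t)$ be the area of $u_n$ in the ball of radius $t$ around one of its points. The isoperimetric inequality for that form gives $a(t)\leq Ca'(t)^2$, so $a(t)\geq t^2/4C$.
\end{proof}

\subsection{Surface dynamics}
The first lemma is an observation of Fuller \cite{Fu}.

\begin{lemma}\label{lem:Lef}
If all the positive iterates of a homeomorphism $g$ of a compact surface $S$ have Lefschetz number $b$, then $\chi(S)=b$.
\end{lemma}

\begin{proof}
The Lefschetz number of $g^k$ is $\sum_z n_zz^k$, where $z\neq0$ runs over the eigenvalues of $g$ in homology and $n_z$ is the signed multiplicity. The sequences $(z^k)_{k\geq1}$ are linearly independent. So $n_1=b$, the other $n_z$ vanish, and $\chi(S)=\sum n_z=b$.
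\end{proof}

Let $V$ be a connected, relatively compact open set of finite topological type in an oriented surface. A \emph{crosscut} is an open arc in $V$ whose closure is an arc with endpoints in $\partial V$. Suppose that no end of $V$ converges to a single point of $\partial V$. We use the following facts about the prime end compactification $V^*$, see \cite{Ma,KLN}.
\begin{itemize}
\item[-] It is a compact surface with interior $V$, and every homeomorphism of $\overline V$ that preserves $V$ induces a homeomorphism of $V^*$.
\item[-] For each $e\in\partial V^*$ there are crosscuts $c_i$ with diameter tending to zero, which cut off disks $D_i\subset V$ whose closures in $V^*$ form a basis of neighborhoods of $e$.
\end{itemize}
The next lemma is the argument of \cite{CL}, under the hypothesis that we will have.

\begin{lemma}\label{lem:prime}
Let $V$ be a connected, relatively compact open set of finite type in an oriented surface. Let $g$ be a homeomorphism of $\overline V$ that preserves $V$ and has no periodic point in $\partial V$. Assume that, outside a compact subset of $V$, the map $g$ preserves a finite measure with a continuous density that does not vanish identically on any crosscut. Then $V^*$ is defined, and $g$ has no periodic point in $\partial V^*$.
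\end{lemma}

\begin{proof}
The ends of $V$ are periodic, so none of them converges to a point of $\partial V$. Suppose that $e\in\partial V^*$ is fixed by an iterate, which we still call $g$. Take $c_i$ and $D_i$ as above, with $c_i$ converging to a point $y\in\partial V$. As $g(y)\neq y$, the crosscuts $c_i$ and $g(c_i)$ are disjoint for large $i$. The disks $D_i$ and $g(D_i)$ intersect, since both approach $e$.

If $c_i\subset g(D_i)$ and $g(c_i)\subset D_i$, then $D_i\cup g(D_i)$ is open and closed in $V$. This is impossible for large $i$. So one of the two crosscuts misses the other disk, and one disk contains the other. Their difference contains a one-sided neighborhood of a crosscut, and therefore has positive measure. This contradicts invariance.
\end{proof}

\section{The vanishing set of $d\alpha$}\label{sec:Z}

In this section $X$ is not assumed to be aperiodic.

\subsection{Moving the flux away from $Z$}

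\begin{lemma}\label{lem:flux}
Let $U$ be $\{f\neq0\}$ or $\{f<0\}$, and let $\sigma$ be the Lipschitz 2-form equal to $d\alpha$ on $U$ and to zero elsewhere. For every $\varepsilon>0$ there is a 1-form $\zeta$ of class $C^1$ on $M$ such that $|\zeta|<\varepsilon$ and $\sigma-d\zeta$ has compact support in $U$. It is smooth on every open set where $\sigma$ is smooth.
\end{lemma}

\begin{proof}
We claim that $\sigma$ is an $L^4$-limit of smooth closed 2-forms $\sigma_n$ with compact support in $U$. By the Hahn--Banach theorem, it suffices to prove that $\int\theta\wedge\sigma=0$ whenever a 1-form $\theta\in L^{4/3}(U)$ pairs to zero with all such forms. By de Rham's theorem, $\theta=dg$ with $g\in W^{1,4/3}_{\mathrm{loc}}(U)$. The differentials of the truncations of $g$ converge to $\theta$ in $L^{4/3}(U)$, so we may assume that $g$ is bounded.

Let $\chi$ be a smooth function that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The function $\chi_\delta=\chi(|f|/\delta)$ on $U$ has compact support, so
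$$\int_U\chi_\delta\,dg\wedge\sigma=-\int_Ug\,d\chi_\delta\wedge\sigma .$$
On the right, the integrand is supported in $\{\delta\leq|f|\leq2\delta\}$. There we have $|d\chi_\delta|\leq C/\delta$ and $|\sigma|\leq C\delta$. The volume of this set tends to zero with $\delta$, and the claim follows.

In particular $\sigma$ is closed, and $[\sigma_n]\to[\sigma]$ in $H^2(M;\R)$. The classes $[\sigma_n]$ belong to the image of $H^2_c(U)$, which is finite-dimensional. Adding to $\sigma_n$ a small combination of finitely many fixed closed forms compactly supported in $U$, we arrange that $[\sigma_n]=[\sigma]$.

Let $G$ be the Green operator of the Hodge Laplacian and $\zeta_n=d^*G(\sigma-\sigma_n)$. Then $d\zeta_n=\sigma-\sigma_n$, and $\zeta_n\to0$ in $W^{1,4}\subset C^0$. Elliptic regularity gives the remaining assertions.
\end{proof}

\begin{Corollary}\label{cor:Zsection}
The set $Z$ has a local section.
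\end{Corollary}

\begin{proof}
Take $U=\{f\neq0\}$, so that $\sigma=d\alpha$ and $\zeta$ is smooth. The form $\alpha-\zeta$ is closed near $Z$, and it is positive on $X$ if $\varepsilon$ is small.
\end{proof}

\subsection{Making the sign constant}

\begin{lemma}\label{lem:gamma}
If $Z\neq M$, there is a smooth 1-form $\gamma$ with $\alpha\wedge d\gamma>0$ on $Z$.
\end{lemma}

\begin{proof}
Otherwise the functions $(\alpha\wedge d\gamma/\mu)|_Z$ form a subspace of $C^0(Z)$ that misses the open cone of positive functions. So they are annihilated by a non-zero positive measure supported in $Z$. Write this measure as $w\mu$, with $w$ a generalized function. Then $d(w\alpha)=0$. Since $d\alpha$ vanishes on the support of the measure, $w\,d\alpha=0$, and hence $dw\wedge\alpha=0$.

The generalized functions $w\circ\varphi_t$ satisfy the same equation, and their masses grow at most exponentially in $|t|$. For $B$ large, put $\chi(t)=e^{-B\sqrt{1+t^2}}$ and
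$$v=\int_\R\chi(t)\,w\circ\varphi_t\,dt .$$
As $|\chi^{(k)}|\leq C_k\chi$, each $X^kv$ is a finite measure. Also $d(X^kv)\wedge\alpha=0$, that is, $d(X^kv)=(X^{k+1}v)\,\alpha$. Thus the derivatives of $v$ of all orders are measures, and $v$ is smooth.

From $|\chi'|\leq B\chi$ we get $|dv|\leq B|\alpha|\,v$. Since $v\geq0$ is not identically zero, Gronwall's inequality shows that it vanishes nowhere. But $v$ is supported in $Z$, a contradiction.
\end{proof}

\begin{prop}\label{prop:sign}
Assume that $Z\neq M$. There are a smooth non-singular vector field $Y$ on $M$ equal to $X$ near $\{f\geq0\}$, a 1-form $\beta$ of class $C^1$, and a smooth 1-form $\gamma$, such that
\begin{equation}\label{eq:weak}
\beta(Y)>0,\qquad d\beta=\rho\,\iota_Y\mu,\qquad \beta\wedge d\gamma>0\ \text{ on } Z,
\end{equation}
where $\rho\geq0$ is a continuous function whose zero set is $Z$.
\end{prop}

\begin{proof}
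Take $\gamma$ from Lemma~\ref{lem:gamma}. Then take $\zeta$ from Lemma~\ref{lem:flux} with $U=\{f<0\}$, and let $\beta_0=\alpha-2\zeta$. For $\varepsilon$ small, $\beta_0(X)>0$ on $M$ and $\beta_0\wedge d\gamma>0$ on $Z$. Let $N$ be a closed neighborhood of $\{f\geq0\}$ disjoint from the support of $\sigma-d\zeta$. Near $N$,
$$d\beta_0=d\alpha-2\sigma=|f|\,\iota_X\mu .$$
So $\ker\beta_0$ is a smooth cooriented plane field on the manifold $U$, and it is a positive contact structure near the closed subset $N\cap U$.

A cooriented plane field on an oriented 3-manifold that is a positive contact structure near a closed set is homotopic, relative to a neighborhood of that set, to a positive contact structure (\cite{El}, \cite[Theorem 1.1]{BEM}). Hence there is a positive contact form $\beta$ on $U$ that equals $\beta_0$ near $N\cap U$. Let $Y$ be a positive multiple of its Reeb vector field that equals $X$ near $N\cap U$. Extend them over $N$ by $\beta_0$ and $X$.
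\end{proof}

\section{Holomorphic curves for degenerate contact forms}\label{sec:curves}

Here $Y$, $\beta$, $\gamma$ and $\rho$ are as in Proposition~\ref{prop:sign}, and orbits are those of $Y$. Notice that $Z$ is invariant. Each flow box has a projection $z$ along the orbits onto a disk, oriented by $\iota_Y\mu$.

\begin{defi}
A smooth map $v$ from an oriented surface $S$ to $M$ is \emph{positive} if, for every flow box, $z\circ v$ is open, discrete and orientation-preserving on the part of $\Int S$ where it is defined.
\end{defi}

An interior intersection of a positive map with an arc of orbit is isolated, has positive index, and persists for the nearby orbits. The goal of this section is the following statement.

\begin{prop}\label{prop:curves}
Let $K$ be a compact invariant set without periodic orbits, and $x\in K$. There are a compact oriented surface $S$ and a positive map $v:S\to M$ with
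$$x\in v(\Int S),\qquad v(\partial S)\subset(M\setminus K)\cup\Int Z .$$
\end{prop}

\subsection{Adapted almost complex structures}
Fix a complex structure $j$ on $TM/\R Y$ that induces the orientation $\iota_Y\mu$. Let $\Lambda$ be an open interval with coordinate $r$, and let $\cV$ be the plane field spanned by $\partial_r$ and $Y$ on $\Lambda\times M$. An almost complex structure $J$ is \emph{adapted} if $J\partial_r$ is a positive constant multiple of $Y$, and $J$ induces $j$ on the quotient by $\cV$. The forms $\iota_Y\mu$ and $d\beta$ are then non-negative on complex lines.

\begin{lemma}\label{lem:dich}
Let $J$ be smooth and adapted, and let $u$ be a connected $J$-curve in $\Lambda\times M$, with projection $v$ to $M$. Either the image of $v$ is a periodic orbit, or $v$ is positive. If $v$ is positive and $\int v^*d\beta=0$, its image lies in $\Int Z$.
\end{lemma}

\begin{proof}
In a flow box, the differential of $z\circ v$ is complex linear for the smoothly varying structure $j\circ v$ on the target. So $z\circ v$ is locally quasiregular. On a connected domain, such a map is either constant, or open, discrete and orientation-preserving with almost everywhere positive Jacobian. By connectedness, the same alternative holds at all points of the curve.

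In the first case, $u$ is a non-constant proper holomorphic map to a leaf $\Lambda\times\Gamma$ of $\cV$, where $\Gamma$ is an orbit. It is therefore onto this leaf. A proper curve has finite area in compact subsets of $\Lambda\times M$, so $\Gamma$ is periodic.

In the second case, $\int v^*d\beta=0$ forces $\rho\circ v=0$. Since $Z$ is invariant and $z\circ v$ is open, the image of $v$ lies in $\Int Z$.
\end{proof}

\subsection{A family of symplectic forms}\label{ss:forms}
The form $d(e^r\beta)$ is degenerate along $\R\times Z$. We approximate it, on $[-1,1]\times M$, by symplectic forms that are all isomorphic to a single symplectization.

Fix a metric on $M$. By \eqref{eq:weak} there is $m\geq1$ with $\beta\wedge(d\gamma+m\,d\beta)>0$ on $M$. Hence there is $c>0$ such that any 1-form $\theta$ and 2-form $\tau$ with $|\theta-\beta|\leq c$ and $|\tau-d\gamma|\leq c$ satisfy
\begin{equation}\label{eq:pos}
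\theta(Y)\geq c,\qquad \theta\wedge(\tau+t\,d\beta)\geq c\,\big(1+(t-m)\rho\big)\,\mu\quad\text{for all }t\geq m .
\end{equation}
Indeed, the case $t=m$ holds by continuity, and $\theta\wedge d\beta=\rho\,\theta(Y)\mu$.

Call a $C^1$ family $(\kappa_r)_{r\in\R}$ of 1-forms on $M$ \emph{admissible} if for each $r$ there is $\varepsilon\in(0,1/m]$ with
$$|d\kappa_r-\varepsilon\,d\gamma|\leq c\,\varepsilon,\qquad|\kappa_r+\partial_r\kappa_r|\leq c .$$
Admissible families form a convex set. For such a family, let $\Theta_\kappa=e^r(\beta+\kappa_r)$. Then
\begin{equation}\label{eq:dTheta}
d\Theta_\kappa=e^r\big(dr\wedge(\beta+\kappa_r+\partial_r\kappa_r)+d\beta+d\kappa_r\big).
\end{equation}
This form is non-degenerate, by \eqref{eq:pos} with $\tau=d\kappa_r/\varepsilon$ and $t=1/\varepsilon$. It is also positive on $(\partial_r,Y)$.

Choose $\varepsilon_0\in(0,1/m]$ with $\varepsilon_0|\gamma|\leq c/20$. Choose a smooth form $\alpha_0$ so $C^1$-close to $\beta+\varepsilon_0\gamma$ that $\kappa^\infty=\alpha_0-\beta$ satisfies
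$$|\kappa^\infty|\leq c/10,\qquad |d\kappa^\infty-\varepsilon_0\,d\gamma|\leq c\,\varepsilon_0 .$$
The constant family $\kappa^\infty$ is admissible, so $\alpha_0$ is a contact form. Let $L$ be the constant that Theorem~\ref{thm:Hut} assigns to it.

Since $\beta$ is only $C^1$ and Lemma~\ref{lem:compact} needs a smooth limit, we introduce an oscillating term. Choose:
\begin{itemize}
\item[-] a smooth 1-form $\lambda$ with $|\lambda-\beta|\leq c/20$ and $|d\lambda-d\beta|\leq c/20$;
\item[-] a smooth 1-periodic function $a$ with $a(s)=s$ for $|s|\leq\frac14$, and with $|a|\leq1$ and $|a'|\leq2$;
\item[-] a smooth function $\psi:\R\to[0,1]$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$, with $|\psi'|\leq2$.
\end{itemize}
For a large integer $n$, set
$$\kappa^n_r=\frac{\psi(r)}{n}\Big(\gamma+a(nr)(\lambda-\beta)\Big)+\big(1-\psi(r)\big)\kappa^\infty .$$
We have $|\kappa^n_r|\leq c/10$ and $|\partial_r\kappa^n_r|\leq c/2$, so this family is admissible with $\varepsilon=\psi/n+(1-\psi)\varepsilon_0$.

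Let $\Theta_n$ be a smooth approximation of $\Theta_{\kappa^n}$ that equals $e^r\alpha_0$ outside a compact subset of $(-2,2)\times M$, and let $\Omega_n=d\Theta_n$. For each $n$ we may take the approximation as $C^1$-close as we like. By convexity, the segment from $e^r\alpha_0$ to $\Theta_n$ then consists of primitives of symplectic forms. Moser's argument gives a diffeomorphism, supported in $(-2,2)\times M$, that identifies $\Omega_n$ with $d(e^r\alpha_0)$. Hence \emph{Theorem~\ref{thm:Hut} holds for every $\Omega_n$, with the same constant $L$.}

\subsection{Proof of Proposition~\ref{prop:curves}}
The plane field $\cV$ is $\Omega_n$-symplectic. Let $J_n$ be the adapted almost complex structure that satisfies $J_n\partial_r=nY$ and preserves the $\Omega_n$-orthogonal of $\cV$. It is smooth. It is $\Omega_n$-compatible, because it preserves two orthogonal symplectic planes and induces the symplectic orientation on each.

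Let $u_n$ be a connected $J_n$-curve in $(-2,2)\times M$ through $(0,x)$ with $\int u_n^*\Omega_n\leq L$. As $x$ is not periodic, its projection to $M$ is positive by Lemma~\ref{lem:dich}.

\smallskip

\textbf{Rescaling the slabs.} For an integer $k$ with $0<|k|<n$, identify $A=(-\frac14,\frac14)\times M$ with a slab in $[-1,1]\times M$ by $r=(k+s)/n$. There $J_n\partial_s=Y$, and \eqref{eq:dTheta} becomes
\begin{equation}\label{eq:slab}
ne^{-r}\,d\Theta_{\kappa^n}=ds\wedge(\lambda+\kappa^n_r)+d\gamma+s\,d\lambda+(n-s)\,d\beta .
\end{equation}
Here $\kappa^n_r=O(1/n)$. The last term has $\cV$ in its kernel, so it does not affect the orthogonal of $\cV$. If the approximations $\Theta_n$ are close enough, it follows that $J_n$ converges on $A$, uniformly and uniformly in $k$, to an adapted structure $J$. This limit is determined by $J\partial_s=Y$ and by preserving the orthogonal of $\cV$ for the smooth closed form
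$$\Omega_0=ds\wedge\lambda+d\gamma+s\,d\lambda .$$
In particular $J$ is smooth. Over a flow box, it is compatible with the sum of $\Omega_0$ and a large multiple of the pullback by $z$ of an area form. So Lemma~\ref{lem:compact} applies to $J$.

Write the right-hand side of \eqref{eq:slab} as $\widetilde\Omega=ds\wedge\theta+\tau+n\,d\beta$, where $\tau=d\gamma+s(d\lambda-d\beta)$. Then $\widetilde\Omega(\partial_s,Y)=\theta(Y)$. Computing $\widetilde\Omega\wedge\widetilde\Omega$, we see that on the orthogonal of $\cV$,
$$\widetilde\Omega=\frac{\theta\wedge(\tau+n\,d\beta)}{\theta(Y)\,\mu}\ \iota_Y\mu .$$
By \eqref{eq:pos}, and again taking $\Theta_n$ close enough, there is $c'>0$ independent of $n$ and $k$ such that
\begin{equation}\label{eq:tame}
n\,\Omega_n(w,J_nw)\geq c'\big(|w|^2+n\,d\beta(w,J_nw)\big)\qquad\text{for all }w\in TA .
\end{equation}

\smallskip

\textbf{Choosing two slabs.} There are $n-1$ disjoint slabs on each side of $r=0$. So on each side there is one in which $u_n$ has $\Omega_n$-area at most $L/(n-1)$. Let $u_n^\pm$ be the corresponding curves in $A$, which may be empty. By \eqref{eq:tame}, their areas are uniformly bounded, and the integrals of $d\beta$ over them tend to zero.

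By Lemma~\ref{lem:compact}, along a subsequence they converge to $J$-curves $u^\pm$, and $d\beta$ vanishes on these. By Lemma~\ref{lem:dich}, each component of $u^\pm$ projects onto a periodic orbit or into $\Int Z$. Periodic orbits are disjoint from $K$. Hence $u^\pm$ project into the open set
$$O=(M\setminus K)\cup\Int Z .$$
By the last assertion of Lemma~\ref{lem:compact}, for some large $n$ the parts of $u_n^\pm$ in $\{|s|\leq\frac18\}$ also project into $O$.

Choose regular values $r_-<0<r_+$ of $r\circ u_n$ in these two parts of the slabs. Then $S=u_n^{-1}([r_-,r_+]\times M)$ is a compact surface, and the projection of $u_n|_S$ to $M$ has the required properties. \qed

\section{Characterization of aperiodic geodesible vector fields}\label{sec:aper}

We now return to $X$. Until \textsection\ref{ss:proof}, we assume that $X$ is aperiodic and that $Z\neq M$.

\subsection{The components of the vanishing set}
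Let $(F,h)$ be a local section of $Z$, given by Corollary~\ref{cor:Zsection}, and let $Z_0=Z\cap F$. \emph{Area} refers to the $h$-invariant density $|d\alpha|$ on $F$, which vanishes exactly on $Z_0$.

The set $Z_0$ contains no closed component of $F$. Otherwise, the union of the finitely many such components would be $h$-invariant, and its saturation by the flow would be an open and closed subset of $M$ contained in $Z$. So there is a compact surface $\Sigma\subset F$ without closed components, on which $h$ and $h^{-1}$ are defined, and with $Z_0\subset\Int\Sigma$.

Finitely many components of $\Sigma\setminus Z_0$ meet $\partial\Sigma$. Let $a_0>0$ be the least of their areas. Call a component of $\Sigma\setminus Z_0$ \emph{small} if its area is less than $a_0$, and let $Z_1$ be the union of $Z_0$ and the small components.

\begin{lemma}\label{lem:Z1}
The set $Z_1\subset\Int\Sigma$ is compact and $h$-invariant, and $\Sigma\setminus Z_1$ has finitely many components. Every small component is periodic under $h$.
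\end{lemma}

\begin{proof}
A small component $H$ has non-empty boundary contained in $Z_0$. Therefore $h(H)$ is a component of $F\setminus Z_0$ that meets $\Sigma$, and it has the same area as $H$. It cannot meet $\partial\Sigma$, since it would then have area at least $a_0$. So $h(H)$ is a small component, and the same holds for $h^{-1}(H)$. The remaining claims follow because only finitely many components have area above a given positive number.
\end{proof}

The homeomorphism $h$ permutes the connected components of $Z_1$. Let $C$ be one of them. Every component of $\Sigma\setminus C$ contains a point outside $Z_1$, since otherwise its union with $C$ would be a connected subset of $Z_1$. So $\Sigma\setminus C$ has finitely many components. Recall the duality
\begin{equation}\label{eq:dual}
\check H^i(B;\Q)\cong H_{2-i}(\Sigma,\Sigma\setminus B;\Q)\qquad\text{for compact }B\subset\Int\Sigma .
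\end{equation}
With $i=0$, it shows that $H_1(\Sigma\setminus C;\Q)$ is finite-dimensional. Thus $\Int\Sigma\setminus C$ has finite type.

Add to $C$ closed annular neighborhoods of the ends of $\Int\Sigma\setminus C$ that accumulate on $C$. We obtain a compact connected surface $P\subset\Int\Sigma$ with $\partial P\neq\emptyset$, such that $P\setminus C\cong\partial P\times[0,1)$. We call $P$ a \emph{collared neighborhood} of $C$. These form a basis of neighborhoods of $C$, and $\check H^*(C)=H^*(P)$.

\begin{lemma}\label{lem:periodic}
Let $C$ be a periodic component of $Z_1$, and $E_C$ its saturation by the flow. Then the collared neighborhoods of $C$ are annuli. The set $E_C$ has arbitrarily small compact neighborhoods $Q\cong T^2\times I$ with $Q\setminus E_C\cong\partial Q\times[0,1)$.
\end{lemma}

\begin{proof}
Let $g$ be the first iterate of $h$ that preserves $C$. Take collared neighborhoods $P'\subset\Int P$ with $g(P')\subset\Int P$. Cap off the $b\geq1$ boundary circles of $P$ with disks, to get a closed surface $\widehat P$. Then $\widehat P\setminus C$ consists of $b$ open disks. Each contains exactly one component of $\widehat P\setminus\Int P'$ and one of $\widehat P\setminus\Int g(P')$, and these components are closed disks. So $g|_{P'}$ extends to a diffeomorphism $\widehat g$ of $\widehat P$ that permutes the centers of the caps.

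Let $G$ be a positive iterate of $\widehat g$ that preserves each component $D$ of $\widehat P\setminus C$. A crosscut of $D$ near $C$ is not contained in $Z_0$, since it would then lie in the component $C$ of $Z_1$. By Lemma~\ref{lem:prime}, $G$ has no periodic point on the boundary of the closed disk $D^*$. Therefore the fixed points of $G^k$ in $D$ have total index $1$, for every $k\geq1$. There are none in $C$, so $G^k$ has Lefschetz number $b$.

By Lemma~\ref{lem:Lef}, $\chi(\widehat P)=b\geq1$. Thus $\widehat P$ is a sphere, $b=2$, and $P$ is an annulus. Moreover $\widehat g$ has a fixed point, which is not in $C$. So $\widehat g$ preserves both disks and fixes both centers.

The flow identifies a neighborhood of $E_C$ with a neighborhood of the suspension of $C$ in the mapping torus of $\widehat g$. The complement of this suspension consists of two copies of $\R^2\times\mS^1$, whose cores $\{0\}\times\mS^1$ are the orbits of the centers. Remove from the mapping torus a large open tube around each core, and let $Q$ be what remains. It is an arbitrarily small compact neighborhood of $E_C$, and $Q\setminus E_C\cong\partial Q\times[0,1)$.

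The interior of $Q$ is diffeomorphic to the complement of the two cores, which is $T^2\times\R$. A compact 3-manifold with this interior is orientable and irreducible with fundamental group $\Z^2$, so it is $T^2\times I$ \cite[Chapter 10]{He}.
\end{proof}

\begin{lemma}\label{lem:finite}
The set $Z_1$ has finitely many periodic components. Every other component lies in the interior of a closed disk $P\subset\Sigma$ such that $\partial P\cap Z_0=\emptyset$ and $P\setminus Z_0$ is connected.
\end{lemma}

\begin{proof}
By \eqref{eq:dual} and Lemma~\ref{lem:Z1}, the space $\check H^1(Z_1;\Q)$ is finite-dimensional. A component of $Z_1$ is the intersection of its open and closed neighborhoods in $Z_1$. By continuity of \v Cech cohomology, $\check H^1(Z_1;\Q)$ surjects onto $\bigoplus\check H^1(C_i;\Q)$ for any finite family of distinct components $C_i$. So only finitely many components have $\check H^1\neq0$. They are permuted by $h$, hence periodic. Conversely, periodic components have $\check H^1\neq0$ by Lemma~\ref{lem:periodic}.

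Let $C$ be a non-periodic component. Its collared neighborhoods are disks. Take one, $P_0$, that misses the periodic components. Take it so small that $P_0\setminus C$ has less area than every component of $\Sigma\setminus Z_1$. Small components lie in periodic components of $Z_1$, so $P_0\cap Z_1=P_0\cap Z_0$.

There is an open and closed subset of $Z_1$ that contains $C$ and lies in $\Int P_0$. Hence there is a compact connected surface in $\Int P_0$ that contains $C$ and whose boundary misses $Z_1$. Filling its holes, we get a disk $P$. A component of $P\setminus Z_0$ that misses $\partial P$ would be a component of $\Sigma\setminus Z_1$, and the bound on the area excludes this.
\end{proof}

Let $E$ be the union of the sets $E_C$, for $C$ periodic. It is a finite disjoint union of compact invariant sets $E_1,\dots,E_k$.

\begin{lemma}\label{lem:W}
Let $W$ be a component of $M\setminus E$.
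\begin{enumerate}
\item A path in $Z$ that meets $E$ is contained in $E$.
\item On $W$, the function $f$ does not change sign and is not identically zero.
\item A component of $\Int Z$ that meets $\overline W$ is contained in $W$, is simply connected, and has no recurrent point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A short path in $Z$ projects along the flow to a path in $Z_0$, which stays in a single component of $Z_1$.

(2) Let $C$ be a non-periodic component of $Z_1$, and $P$ a disk as in Lemma~\ref{lem:finite}. Assign to $C$ the sign of $f$ on the connected set $P\setminus Z_0$. Every neighborhood of a component of $Z_1$ contains points outside $Z_1$. So this sign does not depend on $P$, it is the same for all the non-periodic components in $P$, and it is $h$-invariant. The sign of $f$ thus extends from $W\setminus Z$ to a locally constant function on $W$, and $W\setminus Z\neq\emptyset$.

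(3) Let $G$ be such a component. It is open and invariant, and it meets $W$. By (1) it misses $E$, so $G\subset W$. It is the saturation of a component $D$ of the interior of $Z_0$ in $F$, and $D$ lies in a non-periodic component of $Z_1$. The sets $h^n(D)$ are therefore pairwise disjoint. So $G\cong D\times\R$, with the flow acting by translations.

Take a disk $P\supset D$ as in Lemma~\ref{lem:finite}. A Jordan curve in $D$ bounds a disk in $P$. This disk misses $P\setminus Z_0$, which is connected and contains $\partial P$. So it lies in $D$, and $D$ is simply connected.
\end{proof}

\subsection{A section on each complementary region}

\begin{prop}\label{prop:Wsection}
For every component $W$ of $M\setminus E$, the set $K=\overline W$ has a local section.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:W}(2), after reversing the orientation of $M$ if necessary, $K\subset\{f\geq0\}$. The vector field $Y$ of Proposition~\ref{prop:sign} then equals $X$ near $K$. For $x\in K$, let $v_x:S_x\to M$ be the positive map given by Proposition~\ref{prop:curves}. By openness, $x$ has a neighborhood $B_x$ in $K$ such that the orbit of each point of $B_x$ meets $v_x(\Int S_x)$ at a time in $[-1,1]$. Cover $K$ by finitely many sets $B_{x_i}$.

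By Lemma~\ref{lem:W}(3), the set $(M\setminus K)\cup\Int Z$ is the disjoint union of the open sets $M\setminus K$ and $W\cap\Int Z$. Each boundary loop of a map $v_{x_i}$ lies in one of them. Cap off those in $W\cap\Int Z$ by singular disks in that set. Adding the resulting chains, we obtain a 2-chain $\mathcal C$ whose boundary is disjoint from $K$. Let $\eta_0$ be a closed 1-form on $M\setminus\partial\mathcal C$ whose periods are the intersection numbers with $\mathcal C$.

Let $\nu$ be an ergodic invariant probability measure on $K$, and choose $i$ with $\nu(B_{x_i})>0$. Let $y\in K$ be a recurrent point at which the ergodic theorem holds for $\eta_0(X)$ and for the indicator function of $B_{x_i}$. Its orbit avoids $W\cap\Int Z$, so it meets neither the caps nor the boundary loops. All its intersections with $\mathcal C$ are therefore isolated and positive. Moving $y$ along its orbit, we may assume that it is not on $\mathcal C$.

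Take $T_n\to\infty$ with $\varphi_{T_n}(y)\to y$. Close each arc $\varphi_{[0,T_n]}(y)$ by a short segment disjoint from $\mathcal C$. The intersection number of this loop with $\mathcal C$ is at least $\frac12\nu(B_{x_i})\,T_n-o(T_n)$. Hence $\int\eta_0(X)\,d\nu>0$, and Lemma~\ref{lem:Sch} applies.
\end{proof}

Choose disjoint neighborhoods $Q_1,\dots,Q_k$ of $E_1,\dots,E_k$ as in Lemma~\ref{lem:periodic}. Each component $W$ of $M\setminus E$ is obtained from a component $W_0$ of $M\setminus\bigcup\Int Q_i$ by attaching open collars. The compact manifold $W_0$ is bounded by tori, so $\chi(W_0)=0$.

\begin{prop}\label{prop:Wannulus}
On $W$, the flow is orbit equivalent to the suspension of a diffeomorphism of the open annulus isotopic to the identity. In particular $W_0\cong T^2\times I$.
\end{prop}

\begin{proof}
Let $(F',h')$ be a local section of $\overline W$. Then $W$ is the mapping torus of $h'$ on $F'\cap W$, which is a relatively compact open subset of $F'$. The components of $F'\cap W$ are permuted transitively. They all have the same area, which is positive by Lemma~\ref{lem:W}(2). So there are finitely many. Let $V$ be one of them and $g$ the first return map to $V$. It extends to a homeomorphism of $\overline V$, and $W$ is its mapping torus.

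By Lemma~\ref{lem:W}(2) we have $\int_Vd\alpha\neq0$, so $V$ is not a closed surface. We claim that it has finite type. It is homotopy equivalent to an infinite cyclic cover of $W_0$. Its rational homology groups are thus finitely generated $\Q[t^{\pm1}]$-modules, and the alternating sum of their ranks is $\chi(W_0)=0$. Since $H_0(V;\Q)=\Q$ and $H_2(V;\Q)=0$, the module $H_1(V;\Q)$ has rank zero. So it is finite-dimensional over $\Q$, as claimed.

We have $\partial V\subset E$. By Lemma~\ref{lem:W}(1), no crosscut of $V$ is contained in $Z$. By Lemma~\ref{lem:prime}, $g$ extends to a homeomorphism of the compact surface $V^*$ without periodic points. By Lemma~\ref{lem:Lef}, $V^*$ is an annulus. If $g$ exchanged its boundary circles, its Lefschetz number would be $2$. So $g|_V$ is isotopic to the identity and $W\cong T^2\times\R$. As in Lemma~\ref{lem:periodic}, $W_0\cong T^2\times I$.
\end{proof}

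\subsection{Proof of Theorem~\ref{thm:structure}}\label{ss:proof}
If $Z=M$, then $\alpha$ is closed and $X$ has a connected global section \cite{Ti}. The return map has no periodic point, so the section is a torus by Lemma~\ref{lem:Lef}. This is case (1).

If $Z\neq M$, the assertions of case (2) are Lemma~\ref{lem:periodic}, Lemma~\ref{lem:W}(2) and Proposition~\ref{prop:Wannulus}. The latter also shows that $E\neq\emptyset$. The closed connected manifold $M$ is the union of the $Q_i$ and the $W_0$. These are finitely many copies of $T^2\times I$ glued along their boundaries, so $M$ is a torus bundle over $\mS^1$. \qed

\section{Torus bundles}\label{sec:bundles}

\subsection{Aperiodic examples and proof of Theorem~\ref{thm:main}}
In view of Theorem~\ref{thm:structure}, it remains to construct an example on every oriented torus bundle. Let $A\in SL(2,\Z)$, and let $M_A$ be the quotient of $T^2\times\R$ by $(x,t)\mapsto(Ax,t+1)$. We look for
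$$X=v(t)+b(t)\,\partial_t,\qquad\alpha=\langle p(t),dx\rangle,$$
with $v(t)\in\R^2$ and $p(t)\in(\R^2)^*$. They descend to $M_A$ if $v(t+1)=Av(t)$, $p(t+1)=p(t)\circ A^{-1}$ and $b(t+1)=b(t)$. Equations \eqref{eq:geod} become
\begin{equation}\label{eq:ex}
\langle p,v\rangle=1,\qquad\langle p',v\rangle=0,\qquad b\,p'=0 .
\end{equation}

Fix $p_0\neq0$ and put $p_2=p_0\circ A^{-1}$. For generic $p_1$, the lines through $p_0,p_1$ and through $p_1,p_2$ have irrational slope and miss the origin. Extend the sequence by $p_{i+2}=p_i\circ A^{-1}$. Let $v_i$ be the vector with
$$\langle p_i,v_i\rangle=\langle p_{i+1},v_i\rangle=1 .$$
It has irrational slope, and $v_{i+2}=Av_i$. We alternate two kinds of intervals, using parametrizations that are flat at the endpoints and independent of $i$.
\begin{itemize}
\item[-] For $t\in[\frac i2,\frac i2+\frac14]$, take $b=0$ and $v=v_i$, and let $p$ run along the segment from $p_i$ to $p_{i+1}$.
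\item[-] For $t\in(\frac i2+\frac14,\frac{i+1}2)$, take $b>0$ and $p=p_{i+1}$, and let $v$ run along the segment from $v_i$ to $v_{i+1}$.
\end{itemize}
Equations \eqref{eq:ex} hold on both. Over an interval of the first kind, the flow is an irrational linear flow on each torus. Over an interval of the second kind, $t$ increases strictly along the orbits and never leaves the interval. So $X$ is geodesible and aperiodic. \qed

\begin{Remark}
When $A$ has no positive eigenvalue, or is hyperbolic, these examples have no volume-preserving counterpart, by Theorem~\ref{thm:SHS}. The dissipative intervals let the flow pass from one irrational slope to another without creating periodic orbits.
\end{Remark}

\subsection{Proof of Theorem~\ref{thm:SHS}}
Let $(\alpha,\omega)$ be a SHS with aperiodic Reeb vector field. By \cite[Theorem 3]{CR}, if the conclusion fails then $M$ is a hyperbolic torus bundle. Moreover, after cutting along an invariant torus, the flow on $T^2\times I$ is orbit equivalent to the suspension of a pseudorotation of the annulus. The asymptotic cycles of all invariant measures then lie on a single line $\R e\subset H_1(T^2;\R)$.

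The restrictions of $\alpha$ to the two boundary tori are closed. Let $a_0,a_1\in H^1(T^2;\R)$ be their classes. For a loop $\ell\subset T^2$,
$$\langle a_1-a_0,[\ell]\rangle=\pm\int_{\ell\times I}d\alpha .$$
Since $d\alpha=\iota_X(\alpha\wedge d\alpha)$, the integral is the intersection number of $\ell\times I$ with the asymptotic cycle of the invariant signed measure $\alpha\wedge d\alpha$. This cycle is a multiple of $e$. So $a_1-a_0$ is a multiple of the intersection pairing with $e$, and $\langle a_0,e\rangle=\langle a_1,e\rangle$.

Let $e_0,e_1\in\R e$ be the asymptotic cycles of the two copies of an invariant probability measure on the cutting torus. From $\alpha(X)=1$ we get $\langle a_0,e_0\rangle=\langle a_1,e_1\rangle=1$, so $e_0=e_1\neq0$. The gluing map sends one of these cycles to the other. Hence the monodromy has the eigenvalue $1$, and it is not hyperbolic. \qed

\end{document}
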